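\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{problem}[thm]{Problem}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\stp}{stp}
\newcommand{\ind}{\downarrow}

\begin{document}
\title{Indiscernible arrays and higher group configurations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hrushovski and Zilber showed that indiscernible arrays with certain linear rank functions come from definable groups, and Levi classified the 3-dimensional arrays of rank $m_1+m_2+m_3-2$. We describe all indiscernible arrays in a stable theory, in every dimension and with no condition on the rank. Once its indices are grouped into blocks, an array is a finite tower of independent extensions and generic twisted cocycles. The cocycles take values in connected $*$-definable groups $G_1,G_2,\dots$, which are abelian from $G_2$ on. The Hrushovski--Zilber rank polynomial is an Euler characteristic of such groups, so any negative coefficient in it produces an infinite group. As an application we characterize the rational functions in $n$ variables whose values on a grid of side $n$ satisfy an algebraic constraint.
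\end{abstract}

\section{Introduction}

\subsubsection*{Algebraic constraints on grids}

Fix an algebraically closed field $K$, of any characteristic, and a function $r\in K(t_1,\dots,t_n)$, $n\ge2$, in which every variable occurs. Giving $m$ values to each variable produces a table of $m^n$ values of $r$. These tables form a set of dimension at most $nm$. We say that $r$ has a \emph{constraint of side $m$} if the dimension is smaller.

In characteristic zero, Tao \cite[Theorem 41]{Tao} showed that a polynomial in two variables with a constraint of side 2 is a function of a sum or of a product. Following a suggestion of Hrushovski, Levi \cite{Levi} used the group configuration theorem to treat three variables, when the tables of side 2 have the least possible dimension, namely 4. For any number of variables and any drop in dimension we have the following.

\begin{thm}\label{rational}
The following are equivalent.
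\begin{enumerate}
\item $r$ has a constraint of side $n$.
\item $r$ has a constraint of every side.
\item There are $S\subset\{1,\dots,n\}$ with $|S|\ge2$ and non-constant $\phi_c\in K(t)$, $c\in S$, such that $r$ is algebraic over the field generated over $K$ by the $t_l$, $l\notin S$, together with either all the differences $\phi_c(t_c)-\phi_{c'}(t_{c'})$ or all the ratios $\phi_c(t_c)/\phi_{c'}(t_{c'})$.
\end{enumerate}
For $n\ge3$, side $n$ in (1) cannot be replaced by side $n-1$.
\end{thm}

A generic table of $r$ is an indiscernible array, and such arrays are the real subject of this paper.

\subsubsection*{Indiscernible arrays}

Let $F=(f_{i_1,\dots,i_n})$ be an indiscernible array of finite rank in a stable theory. The rank of a large $m_1\times\dots\times m_n$ box in $F$ is a polynomial $P_F(m_1,\dots,m_n)$. Hrushovski and Zilber \cite[6.3]{HZ} found a group of rank $\lambda$ when the entries have rank one and $P_F=\lambda m_1+m_2-\lambda$. They asked about $m_1+m_2+m_3-2$, and Levi \cite{Levi} showed that there are exactly three forms in that case. Behind both results is a general question: how is an arbitrary indiscernible array built, and what does its rank polynomial count? We answer it as follows. The precise statements are Theorems \ref{main} and \ref{euler}.

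\begin{thm}\label{summary}
Let $F$ be an indiscernible array of dimension $n$ in a stable theory. To each finite set $x$ of indices are attached connected $*$-definable groups $G_1(x),\dots,G_{n-1}(x)$, all but the first abelian, with the following properties.
\begin{enumerate}
\item When the indices are grouped into blocks, $F$ is obtained, up to algebraic closure, by alternately making independent extensions and adjoining a generic twisted $k$-cocycle with values in $G_k(\emptyset)$, for $k=1,\dots,n-1$.
\item All the groups $G_k(x)$ are trivial if and only if $F$ is free, that is, its canonical coordinates $A(x)$ form an independent system.
\item For arrays of finite rank as above,
\[
P_F(|x|)=U(A(x))-U(G_1(x))+U(G_2(x))-U(G_3(x))+\cdots .
\]
\end{enumerate}
\end{thm}

Thus groups account for all dependence in an array beyond that of an independent system. A stable theory has an infinite type-definable group exactly when it has an array which is not free, and one negative coefficient of $P_F$ is enough (Corollary \ref{groups}). Every array with linear $P_F$ consists of invariants of a single group action (Theorem \ref{linear}). In a simple theory, an array which is not free still yields a group configuration (Corollary \ref{simple}).

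For a generic matrix of rank $\lambda$ we have $P_F=\lambda m_1+\lambda m_2-\lambda^2$, and $G_1(\emptyset)$ has rank $\lambda^2=\dim GL_\lambda$. For $f_{ijl}=a_{ij}+b_{jl}+c_{il}$, with independent transcendental summands,
\[
P_F=m_1m_2+m_2m_3+m_1m_3-m_1-m_2-m_3+1,
\]
and the final $+1$ is the rank of $G_2(\emptyset)$. One may think of $G_k$ as the $k$-th homotopy group of the array, and of (1) as its Postnikov tower.

Several earlier ideas enter the proof. The construction of a group from germs is due to Weil and Hrushovski \cite{Hr90,Pillay}. Chernikov, Peterzil and Starchenko \cite{CPS}, and independently Hrushovski, proved an abelian group configuration theorem for a single relation of high arity. Higher groupoids with finite or profinite groups govern type amalgamation \cite{Hr12,GKK}, and our cores resemble the sets used there. The use of dense sets of indices comes from the Aldous--Hoover theory \cite{Kall}. Lemma \ref{shift} is a non-linear form of Nagpal's shift theorem \cite{Nagpal}, proved by a shifting argument in the spirit of Kalai \cite{Kalai}. Part (3) is modelled on the Grothendieck--Serre formula and its version for FI-modules \cite{SS}. For linear $P_F$, a connection with group actions is known for smooth functions \cite{Mikh} and for symmetric fields of rational functions on powers of a curve in characteristic zero \cite{Rov}.

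\section{Preliminaries}

We work in a monster model of $T=T^{eq}$. The theory is stable, except in Section 3, where it need only be simple. We write $\ind$ for non-forking and $\cl$ for algebraic closure (bounded closure in the simple case). Tuples may be infinite, and \emph{$*$-definable} means type-definable in possibly infinitely many variables. The $U$-rank of a set is the supremum of the ranks of its finite subsets. It is additive when finite, and in a strongly minimal set it is Morley rank. Juxtaposition of sets denotes union.

Let $I$ be a disjoint union of finitely many copies $I_c$ of $(\mathbb Q,<)$, called \emph{colours}, and let $\Sigma=\prod_c\mathrm{Aut}(I_c,<)$. A subset of $I$ is \emph{dense} if it is dense in each colour. For a finite $x\subset I$, the argument $|x|$ of a polynomial stands for the vector $(|x\cap I_c|)_c$.

\begin{defn}\leavevmode
\begin{enumerate}
\item An \emph{indiscernible array} of dimension $n$ is a family $F=(f_a)$ of tuples, indexed by the sets $a\subset I$ with at most $n$ elements, such that $f_a\mapsto f_{\sigma a}$ is elementary for each $\sigma\in\Sigma$. For $x\subset I$, $F(x)$ is the set of coordinates of the $f_a$ with $a\subset x$.
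\item $F$ is \emph{symmetric} if the same holds for all colour-preserving permutations $\sigma$. It has \emph{finite rank} if each $f_a$ is a finite tuple of finite $U$-rank.
\item $F$ is \emph{rectangular} if there are $n$ colours and $f_a$ is empty unless $a$ has one element of each colour.
\item For finite $x\subset I$, $F^x$ is the array on $I\setminus x$ with entries $(f_{a\cup b})_{b\subset x}$. Its colours are the intervals of $I\setminus x$. If $F$ is symmetric we keep the original colours instead, and $F^x$ is symmetric.
\end{enumerate}
\end{defn}

The arrays of \cite{HZ,Levi}, extended from $\mathbb N$ to $\mathbb Q$ by compactness, are rectangular. Rectangular arrays are symmetric, because indiscernible sequences in a stable theory are indiscernible sets.

An increasing family $(A_x)$, indexed by finite sets, is an \emph{independent system} if each $A_x$, $x\ne\emptyset$, is independent from $\bigcup_{y\not\supset x}A_y$ over $\bigcup_{y\subsetneq x}A_y$.

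\begin{fact}\label{system}
In an independent system, $A_x$ is independent from $\bigcup_{j=1}^lA_{y_j}$ over $\bigcup_{j=1}^lA_{x\cap y_j}$.
\end{fact}

To see this, adjoin in order of size the $A_z$ for which $z\subset x$ lies in no $y_j$, and use transitivity.

\begin{defn}
For $x\subset I$ let $A(x)=\bigcap_{v\text{ dense}}\cl F(x\cup v)$. The array is \emph{free} if the $A(x)$, $x$ finite, form an independent system.
\end{defn}

So $A(x)$ contains $F(x)$, and also everything about the indices in $x$ that can be recovered from any dense set of auxiliary indices. The corresponding sets for $F^x$ are the $A(x\cup y)$.

\begin{defn}\label{cocycle}
Let $V$ be an infinite linearly ordered set and $k\ge1$. A \emph{cocycle system} of degree $k$ over $B$, with connected $*$-definable group $G$, consists of sets $X_s$ for $s\in[V]^{k+1}$ and relations $R_t\subset\prod_{s\subset t}X_s$ for $t\in[V]^{k+2}$, of the following form. All the data are $*$-definable over $B$.
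\begin{enumerate}
\item If $k=1$, there is a groupoid on the objects $V$, all isomorphic and with vertex group $G$, such that $X_{vw}=\mathrm{Hom}(v,w)$ for $v<w$ and the $R_t$ are the graphs of composition.
\item If $k\ge2$, then $G$ is abelian, each $X_s$ is a $G$-torsor, and $R_t$ is an orbit of the group $\{(g_0,\dots,g_{k+1}):\sum(-1)^ig_i=0\}$. Here $g_i$ acts on the face which omits the $i$-th vertex of $t$.
\end{enumerate}
A \emph{generic solution} is a family $z_s\in X_s$ which satisfies all the $R_t$, and such that for each $w\in V$ the $z_s$ with $w\in s$ are generic and independent over $B$.
\end{defn}

After origins are chosen in the torsors, the relations in (2) read $\delta z=\kappa$, where $\delta$ is the simplicial coboundary. The $z_s$ with $w\in s$ determine all the others, so the system determines the type of a generic solution over $B$.

Let $V$ be a family of disjoint subsets of $I$. For $s\subset V$ we write $F(s)$ and $A(s)$ for $F(\bigcup s)$ and $A(\bigcup s)$, and we put
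\[
B_k(s)=\cl\bigcup\{A(t):t\subset s,\ |t|\le k\},\qquad B_k=B_k(V).
\]

\begin{thm}\label{main}
Let $F$ be an indiscernible array of dimension $n$ in a stable theory, and let $V$ be a partition of $I$ into infinitely many dense sets. Then the $A(v)$, $v\in V$, are independent over $A(\emptyset)$, and $B_n=\acl F(I)$. For each $k\ge1$ there is a cocycle system of degree $k$ over $B_k$, with group $G_k$ and a generic solution $(z_s)$, such that:
\begin{enumerate}
\item $X_s$ is defined over $B_k(s)$, and $R_t$ is defined over $B_k(t)$.
\item $z_s\in A(s)$, and $A(s)$ is independent from $\bigcup_{t\not\supset s}A(t)$ over $B_k(s)z_s$.
\end{enumerate}
Write $G_k(x)$ for the groups of $F^x$. They are trivial for $k\ge n$, and $F$ is free if and only if they are trivial for all $k\geq 1$ and all finite $x$.
\end{thm}

So $B_{k+1}$ arises from $B_k$ by solving a cocycle system generically, and then extending independently over each $(k+1)$-element set. By back-and-forth, $V$ is unique up to $\Sigma$. The construction of $G_k$ is otherwise canonical up to definable isomorphism, so the groups are invariants of $F$.

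\begin{thm}\label{euler}
Let $F$ be a symmetric array of finite rank in a stable theory. There is a polynomial $P_F$ with $U(F(x))=P_F(|x|)$ whenever $x$ has enough elements of each colour. For every finite $x\subset I$,
\[
P_F(|x|)=U(A(x))+\sum_{k\ge1}(-1)^k\,U(G_k(x)).
\]
All the ranks are finite, and $G_k(x)$ is trivial for $k>\deg P_F$.
\end{thm}

\section{The core of a simplex}

In this section $T$ is simple. We isolate the part of $A(s)$ which depends on the rest of the array.

\begin{defn}
A set $v\subset I$ is an \emph{anchor} if for all $x,y_1,\dots,y_l\supset v$, $l\ge1$, the set $F(x)$ is independent from $\bigcup_jF(y_j)$ over $\bigcup_jF(x\cap y_j)$.
\end{defn}

\begin{lem}\label{dense}
Every dense set $v$ is an anchor. In fact $\tp(\bigcup_jF(y_j)/F(x))$ is finitely satisfiable in $\bigcup_jF(x\cap y_j)$.
\end{lem}

\begin{proof}
A formula in this type involves finitely many indices. Some $\sigma\in\Sigma$ fixes those which lie in $x$ and moves the others into $v$.
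\end{proof}

A superset of an anchor is an anchor. If $x$ is an anchor and $v,w$ are disjoint dense sets, then $F(xv)\ind_{F(x)}F(xw)$, so $A(x)=\cl F(x)$. We may therefore replace $F$ by $A$ in the anchor property.

\begin{defn}
A \emph{simplex} is a finite non-empty set $s$ of disjoint non-empty subsets of $I$, its \emph{vertices}, whose union has dense complement. We write $sw$ for $s\cup\{w\}$ and $s-v$ for $s\setminus\{v\}$, and put
\[
\partial s=\bigcup_{v\in s}A(s-v),\qquad D(s)=\bigcup_{v\in s}A(I\setminus v),\qquad H(s)=A(s)\cap\cl D(s).
\]
We call $H(s)$ the \emph{core} of $s$. It contains $\partial s$, and it is \emph{trivial} if it equals $\cl\partial s$.
\end{defn}

For an anchor $w$ disjoint from $\bigcup s$, the anchor property with the sets $I\setminus v$, $v\in s$, gives
\begin{equation}\label{cone}
A(s)\ind_{E_w}D(s),\qquad\text{where }E_w=\bigcup_{v\in s}A(sw-v)\subset D(s).
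\end{equation}

\begin{lem}\label{core}
Let $s$ be a simplex, one of whose vertices is an anchor.
\begin{enumerate}
\item $A(s)\ind_{H(s)}D(s)$.
\item If $w\notin s$ is an anchor and $sw$ is a simplex, then $H(s)\subset\cl\bigcup_{v\in s}H(sw-v)$.
\item If $s$ has one vertex, then $H(s)=A(\emptyset)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose disjoint dense sets $w,w'$ outside $\bigcup s$. By \eqref{cone}, the canonical base of $\tp(A(s)/\cl D(s))$ lies in $A(sw)\cap A(sw')$. This intersection is $A(s)$, since $\bigcup s$ is an anchor.

(2) By \eqref{cone}, $H(s)\subset\cl E_w$. For each face $t=sw-v$, the set $D(t)$ contains $H(s)$ and the sets $A(sw-v')$, $v'\ne v$. So (1), applied to $t$, allows us to replace $A(t)$ by $H(t)$. Do this for one face after another.

(3) By (2), $H(\{v\})=H(\{u\})$ whenever $\{v,u\}$ is a simplex of anchors. Let $s=\{v\}$ and let $w_0$ be dense. There are dense sets $u$ and $w\subset w_0$ such that $\{v,u\}$ and $\{u,w\}$ are simplices. Hence $H(s)\subset A(w_0)$. As $w_0$ was arbitrary, $H(s)\subset A(\emptyset)$. The other inclusion is clear.
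\end{proof}

\begin{lem}\label{skeleton}
Let $V$ be a family of anchors whose finite non-empty subsets are simplices. Let $k\ge1$ and let $s\subset V$ be finite and non-empty.
\begin{enumerate}
\item $A(s)\ind_{B_k(s)}B_k$.
\item If $|s|=k+1$ and $\rho\in[s]^k$, then $A(s)\ind_{B_k}\bigcup\{A(t):t\in[V]^{k+1},\ t\not\supset\rho\}$.
\item $B_k(sw)\ind_{B_k(s)}B_k(sw')$ for distinct $w,w'\in V\setminus s$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Fix $v\in s$ and use the anchor $v$ with the sets $tv$, where $|t|\le k$ and $t\not\subset s$. Each $tv$ meets $s$ in at most $k$ vertices.

(2) Write $s=\rho v$ and use the anchor $v$ with the sets $tv$, where $t\not\supset\rho$. This shows that $A(s)$ is independent over $\partial s$ from the union of all $A(t)$ with $t\not\supset\rho$. The closure of this union and $\partial s$ contains $B_k$.

(3) Combine (1) with $A(sw)\ind_{A(s)}A(sw')$.
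\end{proof}

The next lemma says that a core does not depend on the size of the vertices.

\begin{lem}\label{enlarge}
Let $s=tv$ and $s'=tv'$ be simplices of anchors, where $t\ne\emptyset$ and $v\subset v'$. Then $H(s)\ind_{\partial s}\partial s'$ and $H(s')=\cl(H(s)\cup\partial s')$.
\end{lem}

\begin{proof}
The anchor $v$, with the sets $s'-u$ for $u\in t$, gives $A(s)\ind_{\partial s}\partial s'$. Taking $w$ outside $\bigcup s'$ in \eqref{cone} gives $H(s)\subset\cl D(s')$, so $H(s)\subset H(s')$.

The anchor $v$, with the sets $I\setminus u$ for $u\in t$ and $v\cup(I\setminus v')$, shows that $A(s')$ is independent from $D(s')$ over $A(s)\cup\partial s'$. Since $\partial s'\subset D(s')\subset D(s)$, Lemma \ref{core}(1) shows that $A(s)$ is independent from $D(s')$ over $H(s)\cup\partial s'$. By transitivity so is $A(s')$, which gives the remaining inclusion.
\end{proof}

\begin{lem}\label{free}
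$F$ is free if and only if in every $F^x$ every simplex with dense vertices has trivial core.
\end{lem}

\begin{proof}
If $F$ is free, the cores are trivial by Fact \ref{system} and finite character.

For the converse, consider simplices $s=y\cup b$, where $y$ consists of singletons and $b$ of dense sets. We identify $y$ with a finite subset of $I$. We prove $A(s)\ind_{\partial s}D(s)$ by downward induction on $|b|$. The case $b=\emptyset$ is freeness. If $|b|>n$, each entry misses a vertex in $b$, so $A(s)=\cl\partial s$.

For the induction step choose a dense $w$ such that $sw$ is a simplex. By \eqref{cone} it is enough to show $A(s)\ind_{\partial s}E_w$. Let $E=\bigcup_{u\in b}A(sw-u)$. The hypothesis for $F^y$ and Lemma \ref{core}(1) give $A(s)\ind_{\partial s}E$; this is vacuous if $b=\emptyset$.

Now adjoin to $\partial s\cup E$ the sets $A(t)$, where $t=y'\cup bw$ and $y'\subsetneq y$, in order of the size of $y'$. When we reach $t$, the set $C$ built so far contains $\partial t$, and $C\cup A(s)\subset D(t)$. By the induction hypothesis $A(t)\ind_CA(s)$. So independence from $A(s)$ over $\partial s$ is preserved. The final set contains $E_w$.
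\end{proof}

A \emph{group configuration} over $C$ consists of six tuples on the edges of a tetrahedron, such that each edge of a triangle is in the closure of $C$ and the other two, and any three edges which do not form a triangle are independent over $C$. It is \emph{non-trivial} if the tuples are not in $\cl C$. For the group it determines in a simple theory see \cite{BTW}.

\begin{cor}\label{simple}
A simple theory with an array which is not free has a non-trivial group configuration.
\end{cor}

\begin{proof}
After passing to some $F^x$, the simplices with $k+1$ dense vertices, which are all conjugate under $\Sigma$, have non-trivial cores for some $k\ge1$. Take a partition $V$ into infinitely many dense sets, a set $\eta\in[V]^{k-1}$, and four further vertices. Put $H(\eta vw)$ on the edge $vw$, and let $C$ be the union of $B_k$ and the $H(t)$ with $t\in[V]^{k+1}$, $t\not\supset\eta$. Lemma \ref{core}(2) deals with the triangles. Any other three edges form a tree. Remove its leaves $v$ one at a time, applying Lemma \ref{skeleton}(2) with $\rho=\eta v$. This gives independence and, with Lemma \ref{skeleton}(1), non-triviality.
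\end{proof}

\section{The group configuration in degree $k$}

From now on $T$ is stable. This section does not use arrays.

\begin{thm}\label{config}
Let $V$ be an infinite linearly ordered set, $k\ge1$ and $B=\acl B$. Let $h_s$, $s\in[V]^{k+1}$, be tuples such that:
\begin{enumerate}
\item[(S1)] If $s\subset t\in[V]^{k+2}$, then $h_s\in\dcl(B,\ h_{s'}:s'\subset t,\ s'\ne s)$.
\item[(S2)] If $\rho\in[s]^k$, then $h_s\ind_B(h_{s'}:s'\not\supset\rho)$.
\end{enumerate}
Then there is a cocycle system of degree $k$ over $B$, with a generic solution $(z_s)$, such that $z_s$ and $h_s$ are interdefinable over $B$.

Suppose also that $B(t)\subset B$ is an increasing family of algebraically closed sets, for finite $t\subset V$ with $|t|>k$, such that $(h_s)_{s\subset t}\ind_{B(t)}B$ and $B(tw)\ind_{B(t)}B(tw')$ for distinct $w,w'\notin t$. Then $X_s$ and the map $h_s\mapsto z_s$ can be taken over $B(s)$, and $R_t$ over $B(t)$.
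\end{thm}

We recall the standard tools; see \cite{Hr90} and \cite[Chapters 1 and 5]{Pillay}. Two $*$-definable functions have the same \emph{germ} at a stationary type $p$ over $B$ if they agree at a realization of $p$ which is generic over their parameters.

\begin{fact}\label{germs}\leavevmode
\begin{enumerate}
\item A germ $g$ at $p$ is coded by a tuple of imaginaries. If $a\models p|Bg$, the value $ga$ is well defined and lies in $\dcl(Bga)$.
\item A $*$-definable group is a projective limit of type-definable groups. It is connected if it has a stationary type invariant under right translations. This type is then its unique generic type, and every element is a product of two generic elements.
\item A stationary type or $*$-definable set which is defined over each of $C_1,C_2\supset C$, where $C=\acl C$ and $C_1\ind_CC_2$, is defined over $C$.
\end{enumerate}
\end{fact}

By a germ $p\to p'$ we mean an invertible germ which takes generic realizations of $p$ to generic realizations of $p'$. Below, independence and genericity are over $B$ unless stated otherwise. The first lemma is the Weil--Hrushovski construction, for groupoids.

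\begin{lem}\label{groupoid}
Let $p_v$, $v\in W$, be stationary types, with $W$ infinite. For $v\ne w$ let $g_{vw}:p_v\to p_w$ be germs such that $g_{wv}=g_{vw}^{-1}$, $g_{vw}g_{uv}=g_{uw}$ and $g_{vu}\ind g_{vw}$ for distinct $u,v,w$. Put $q_{vw}=\tp(g_{vw}/B)$. Then
\[
G_v=\{\beta^{-1}\alpha:\alpha,\beta\models q_{vw}\}
\]
does not depend on $w$ and is a connected $*$-definable group. The element $\beta^{-1}\alpha$ is generic when $\alpha\ind\beta$. The $G_v$ and the cosets $g_{vw}G_v$ form a groupoid, $*$-definable over $B$, whose generic arrows $v\to w$ are the realizations of $q_{vw}$.
\end{lem}

\begin{proof}
Call the displayed set $G_v^w$. Let $S_v^w$ be the group of germs $g:p_v\to p_v$ such that $\gamma\models q_{vw}|Bg$ implies $\gamma g\models q_{vw}|Bg$. Writing $g=\gamma^{-1}(\gamma g)$ shows that $S_v^w\subset G_v^w$.

Let $u\ne w$, let $\alpha,\beta\models q_{vu}$ and let $\gamma\models q_{vw}|B\alpha\beta$. By the hypotheses and stationarity, $\gamma\beta^{-1}\models q_{uw}|B\alpha\beta$, and then $\gamma\beta^{-1}\alpha\models q_{vw}|B\alpha\beta$. So $G_v^u\subset S_v^w$. Hence all these sets coincide and form a $*$-definable group. The type of $\beta^{-1}\alpha$, for independent $\alpha$ and $\beta$, is right invariant.

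The coset $\alpha G_v$ is the same for all $\alpha\models q_{vw}$, and so is $G_w\alpha$. Taking $\alpha$ generic over $g\in G_v$ shows that $\alpha g\in G_w\alpha$. By symmetry the two cosets are equal, and the last assertion follows.
\end{proof}

Call a germ $\lambda:p\to p$ \emph{moving} if $\lambda a\ind a$ for $a\models p|B\lambda$.

\begin{lem}\label{moving}\leavevmode
\begin{enumerate}
\item Let $\beta_1,\beta_2$ be independent realizations, over $E\supset B$, of a stationary type of germs $p\to p'$. If $\beta_1a\ind_Ea$ for $a\models p|E\beta_1$, then $\beta_2^{-1}\beta_1$ is moving.
\item Let $\lambda$ be moving, and let $g,g':p\to p$ commute with all realizations of $\tp(\lambda/B)$. If $ga=g'a$ for some $a\models p$ with $a\ind g$ and $a\ind g'$, then $g=g'$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $a\models p|E\beta_1\beta_2$, then $\beta_1a\models p'|Ea\beta_2$, and so $\beta_2^{-1}\beta_1a\models p|Ea\beta_2$.

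(2) We may take $\lambda\ind gg'a$. Then $b=\lambda a$ is generic over $g$ and $g'$ together, and $gb=\lambda(ga)=\lambda(g'a)=g'b$.
\end{proof}

Call a connected $*$-definable group $G$ of germs $p\to p$ \emph{regular} if its generic elements are moving, and if $ga=g'a$ with $a\ind g$ and $a\ind g'$ implies $g=g'$ for $g,g'\in G$.

\begin{lem}\label{torsor}
If $G$ is regular, there are a $G$-torsor $X$ and a bijection $a\mapsto\hat a$ from the realizations of $p$ to the generic points of $X$, such that $\widehat{ga}=g\hat a$ when $a\ind g$. Both are $*$-definable over any algebraically closed set over which $p$ and $G$ are defined.
\end{lem}

\begin{proof}
For independent $a,b\models p$ there is a unique $g\in G$ with $g\ind b$ and $gb=a$. Denote it by $a/b$; it is generic over $b$. Let $\hat a$ be the germ of $b\mapsto a/b$, and let $X$ be the set of germs of the functions $b\mapsto g\cdot(a/b)$, where $g\in G$ and $a\models p$. The group acts freely on $X$. Uniqueness gives $\widehat{ga}=g\hat a$ for $a\ind g$. In particular $\hat a=(a/b)\hat b$, so the action is transitive and $\hat a$ is generic. The map is injective because $a=(a/b)b$.
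\end{proof}

\begin{proof}[Proof of Theorem \ref{config}]
Let $p_s=\tp(h_s/B)$. By (S2), the $h_s$ whose index contains a given vertex are independent.

Let $\rho\in[V]^k$ and let $v,w\notin\rho$ be distinct. By (S1), $h_{\rho v}$ and $h_{\rho w}$ are interdefinable over $B$ and the parameters $h_{(\rho-j)vw}$, $j\in\rho$. By (S2), each of them is generic over all $h_s$ with $s\not\supset\rho$. We get germs
\[
g^\rho_{vw}:p_{\rho v}\to p_{\rho w},\qquad g^\rho_{vw}h_{\rho v}=h_{\rho w},
\]
and evaluation at $h_{\rho u}$ shows that $g^\rho_{vw}g^\rho_{uv}=g^\rho_{uw}$. The parameters of $g^\rho_{vu}$ and $g^\rho_{vw}$ belong to distinct faces containing $v$, so they are independent. Lemma \ref{groupoid} therefore gives, for $s=\rho v$, a connected group $G_{s,v}$ of germs of $p_s$. Its generic elements are moving, by Lemma \ref{moving}(1), since $h_{\rho v}\ind h_{\rho w}$.

Now let $s=\eta uv$ with $|\eta|=k-1$, and take two new vertices $u',v'$. Put
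\[
\alpha=g^{\eta u}_{vv'},\qquad\alpha'=g^{\eta u'}_{vv'},\qquad\beta=g^{\eta v}_{uu'},\qquad\beta'=g^{\eta v'}_{uu'}.
\]
Let $e=h_{\eta uu'}$. Let $E$ be the algebraic closure of $B$ and all the other $h_t$ with $\{u,u'\}\subset t\subset su'v'$. Let $d$ be the tuple of parameters of $\alpha$, namely $h_{\eta vv'}$ and the $h_{(\eta-j)uvv'}$, $j\in\eta$.

\medskip\noindent\emph{Claim 1. The sets $E,d,e,h_s$ are independent, $\alpha,\alpha'\in\dcl(Ed)$, $\beta,\beta'\in\dcl(Ee)$, and $\beta'\alpha=\alpha'\beta$.}

\smallskip
The faces occurring in $E,d,e,h_s$ are distinct. All except $\eta vv'$ contain $u$, and none except $\eta vv'$ contains $\eta v'$. So (S2) gives the independence.

The parameters of $\beta$ and $\beta'$ belong to faces containing $u$ and $u'$. The parameters of $\alpha'$ are $h_{\eta vv'}$ and the $h_{(\eta-j)u'vv'}$. The latter lie in $\dcl(Ed)$, by (S1) for $(\eta-j)uu'vv'$. Finally, both $\beta'\alpha$ and $\alpha'\beta$ send the generic point $h_s$ to $h_{\eta u'v'}$.

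\medskip\noindent\emph{Claim 2. The groups $G_{s,u}$ and $G_{s,v}$ are regular and commute with each other.}

\smallskip
Take $d_1,d_2\models\tp(d/E)$ and $e_1,e_2\models\tp(e/E)$, all four independent over $E$. Let $\alpha_i,\alpha_i'$ and $\beta_j,\beta_j'$ be the corresponding germs. By stationarity $\beta_j'\alpha_i=\alpha_i'\beta_j$ for all $i,j$. So $g=\alpha_2^{-1}\alpha_1$ satisfies
\[
\beta_1g\beta_1^{-1}=(\alpha_2')^{-1}\alpha_1'=\beta_2g\beta_2^{-1}.
\]
Thus $\lambda=\beta_2^{-1}\beta_1\in G_{s,u}$ commutes with $g$. Since $d\ind E$, the element $g$ is generic in $G_{s,v}$ over $\lambda$. Hence $\lambda$ centralizes $G_{s,v}$, and so do its conjugates over $B$.

By (S2) with $\rho=\eta u'$, the tuple $\beta h_s=h_{\eta u'v}$ is independent from $Eh_s$. So $\lambda$ is moving, and $G_{s,v}$ is regular by Lemma \ref{moving}. By symmetry $G_{s,u}$ is regular too.

For $a\models p_s|B\lambda$, the pair $(a,\lambda a)$ is independent. So some generic element of $G_{s,u}$, independent from $a$, sends $a$ to $\lambda a$. By regularity this element is $\lambda$. Therefore the generic elements of $G_{s,u}$ centralize $G_{s,v}$, and the claim follows.

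\medskip
Let $v$ be the last vertex of $s$. Let $X_s$ be the torsor which Lemma \ref{torsor} attaches to $G_{s,v}$, and put $z_s=\hat h_s$. Under the additional hypothesis, $p_s$ is defined over $B(s)$, and $G_{s,v}$ is defined over $B(sw)$ for every $w\notin s$. By Fact \ref{germs}(3), the group, the torsor and the map $h_s\mapsto z_s$ are defined over $B(s)$. It remains to find the relations.

\medskip\noindent\emph{Claim 3. The theorem holds for $k=1$.}

\smallskip
For $o\in V$, the germs $g^o_{vw}$ generate a groupoid $Q^o$ on $V-o$. We can write $g^o_{vw}=\gamma^o(h_{vw})$ with $\gamma^o$ a $*$-definable map. This map is injective on the realizations of $p_{vw}$, because $h_{vw}$ is a function of a generic $h_{ov}$ and its image under $g^o_{vw}$. So we may identify these realizations with the generic arrows $v\to w$ of $Q^o$, for $v<w$.

Claim 1 with $\eta=\emptyset$ says that for independent $a\models p_{vw}$ and $e\models p_{oo'}$,
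\[
\gamma^w(e)\,\gamma^o(a)=\gamma^{o'}(a)\,\gamma^v(e).
\]
Given a closed word in generic arrows and their inverses which avoids $o$ and $o'$, choose $e$ generic over its letters. Its values in $Q^o$ and $Q^{o'}$ are then conjugate, so it is trivial in one exactly when it is trivial in the other. Hence the $Q^o$ agree on their common objects and form one groupoid on $V$. The $h_{vw}$ are a generic solution for it.

In this groupoid $g^v_{ww'}$ is the germ of composition with a generic arrow $w\to w'$. So $G_{vw,w}$ is the vertex group at $w$, and the identification of generic points extends uniquely to an isomorphism of torsors $\mathrm{Hom}(v,w)\cong X_{vw}$. Under the additional hypothesis, the graph of composition $R_t$ is defined over $B(to)$ for every $o\notin t$, and hence over $B(t)$.

\medskip\noindent\emph{Claim 4. The theorem holds for $k\ge2$.}

\smallskip
We begin with an Eckmann--Hilton argument. Let $u,v,j$ be distinct vertices of $s$, let $g\in G_{s,u}$ be generic and let $a\models p_s|Bg$. Some $g'\in G_{s,v}$ independent from $a$ has $g'a=ga$. Both $g$ and $g'$ centralize $G_{s,j}$, so $g=g'$ by Lemma \ref{moving}(2). Thus all the $G_{s,v}$ are one group $G_s$, which is abelian by Claim 2.

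Conjugation by $g^\rho_{vw}$ is an isomorphism $G_{\rho v}\to G_{\rho w}$. It depends only on the coset $g^\rho_{vw}G_{\rho v}$, so it is defined over $B$. Consider the connected graph of injective $(k+1)$-tuples from $V$, in which an edge replaces one coordinate by a new vertex. Each edge carries one of these isomorphisms. Replacing the same coordinate twice has the effect of a single replacement. By Claim 1, replacements of different coordinates by two new vertices commute.

Given a closed path, choose a tuple $o$ of vertices which do not occur in it. From each tuple on the path we can reach $o$ by replacing the coordinates one at a time, and the resulting isomorphism does not depend on the order. These isomorphisms are compatible with each edge of the path: replace first the coordinate which that edge changes. So the composite along a closed path is the identity. Using increasing enumerations, we may therefore identify all the $G_s$ with one group $G$, compatibly with all edges between increasing tuples.

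Let $t\in[V]^{k+2}$ have faces $s_0,\dots,s_{k+1}$, and let $q=\tp(z_{s_0},\dots,z_{s_{k+1}}/B)$. The increasing tuples $s_i$ and $s_{i+1}$ differ in one coordinate. The germ which sends $h_{s_i}$ to $h_{s_{i+1}}$ is defined over the other faces, and it commutes with the action of $G$. So $q$ is invariant under translation of the coordinates $i$ and $i+1$ by the same element of $G$. These translations generate the group $N=\{(g_i):\sum(-1)^ig_i=0\}$.

Let $z,z'$ be independent realizations of $q$. There is a unique $g\in N$ such that $gz$ and $z'$ agree in the coordinates $1,\dots,k+1$. These coordinates of $z'$ are generic and independent over $z$, so $g\ind z$ and $gz\models q$. By (S1), $gz=z'$. Hence all realizations of $q$ lie in one $N$-orbit $R_t$, and $q$ is its generic type. In particular $N$ is the stabilizer of $q$ in $\prod_iG_{s_i}$. Under the additional hypothesis $q$ is defined over $B(t)$, and therefore so is $R_t$.
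\end{proof}

\section{Main Theorem}

Lemma \ref{core}(2) gives (S1) with algebraic closure in place of definable closure. For dense vertices this can be improved. If the simplex $s$ has a dense vertex, put
\[
D^0(s)=\bigcup_{v\in s}F(I\setminus v),\qquad h(s)=\dcl F(s)\cap\dcl D^0(s).
\]

\begin{lem}\label{dclcore}
Let $s$ have a dense vertex. Then $H(s)=\acl h(s)$. If $w\notin s$ is dense and $sw$ is a simplex, then $h(s)\subset\dcl\bigcup_{v\in s}h(sw-v)$.
\end{lem}

\begin{proof}
Let $E^0_w=\bigcup_{v\in s}F(sw-v)$. By Lemma \ref{dense}, $\tp(D^0(s)/F(sw))$ is finitely satisfiable in $E^0_w$. It follows that $h(s)\subset\dcl E^0_w$, that $F(s)\ind_{E^0_w}D^0(s)$, and that $\tp(D^0(s)/E^0_w)$ is stationary. So $\tp(F(s)/D^0(s))$ and $\tp(F(s)/E^0_w)$ have the same set $\mathcal Q$ of global non-forking extensions.

For a formula $\varphi$, let $e_\varphi$ code the finite set of $\varphi$-definitions of the members of $\mathcal Q$. Then $e_\varphi\in\dcl E^0_w$ for every $w$. For disjoint $w,w'$, finite satisfiability gives $\dcl F(sw)\cap\dcl F(sw')=\dcl F(s)$. Hence $e_\varphi\in h(s)$. So $F(s)\ind_{h(s)}D^0(s)$, which implies $H(s)=\acl h(s)$.

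Suppose next that $b,c\in\dcl D^0(s)$ and $b\in\dcl(F(s)c)$. Let $\varphi(a;b,c)$ witness this, where $a\in F(s)$ and $\varphi(x;y,z)$ has at most one solution $y$ for any $x,z$. The set
\[
\{(b',c'):\varphi(x;b',c')\in q\text{ for all }q\in\mathcal Q\}
\]
is the graph of an $e_\varphi$-definable partial function which sends $c$ to $b$. So $b\in\dcl(h(s)c)$.

Starting from $h(s)\subset\dcl E^0_w$, apply this observation to each face $t=sw-v$ in turn, to replace $F(t)$ by $h(t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The $A(v)$ are independent over $A(\emptyset)$ by Lemma \ref{core}(1) and (3). Each entry involves at most $n$ blocks, so $B_n=\acl F(I)$.

Fix $k$, order $V$, and let $h_s$ enumerate $h(s)$ for $s\in[V]^{k+1}$. By Lemmas \ref{dclcore} and \ref{skeleton}, all the hypotheses of Theorem \ref{config} hold with $B=B_k$ and $B(t)=B_k(t)$. This gives the cocycle system and (1). We also get $H(s)=\acl(B_k(s)z_s)$, so (2) is Lemma \ref{core}(1).

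Since $z_s$ is generic in a $G_k$-torsor and $z_s\ind_{B_k(s)}B_k$, we have
\begin{equation}\label{rank}
U(G_k)=U(H(s)/\partial s).
\end{equation}
In particular $G_k$ is trivial exactly when $H(s)$ is trivial. This is the case for $k\ge n$. The criterion for freeness is now Lemma \ref{free}.
\end{proof}

To count ranks we need finite anchors.

\begin{lem}\label{shift}
If $F$ is symmetric and of finite rank, there is $N$ such that every finite $v\subset I$ with at least $N$ elements of each colour is an anchor.
\end{lem}

\begin{proof}
Let $a=(a_1,\dots,a_l)$, $l\le n$, be distinct indices, and let $Z_1\subset\dots\subset Z_l$ be finite sets disjoint from $a$. Put
\[
\mu(a,Z)=U\Big(f_a\Big/\bigcup_jF\big((a\cup Z_j)\setminus\{a_j\}\big)\Big).
\]
By symmetry, $\mu$ depends only on the colours of the $a_j$ and the numbers $|Z_j\cap I_c|$. It is non-increasing in these numbers and takes finitely many values. By Dickson's lemma there is $N_0$ such that $\mu$ depends on them only through $\min(|Z_j\cap I_c|,N_0)$. Let $N=N_0+n$.

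Let $v$ be as in the statement, and let $v,y,z$ be disjoint finite sets with $y\ne\emptyset$. We compute the rank of $F(vy)$ over $\bigcup_{i\in y}F(vzy\setminus\{i\})$. The new entries are the $f_a$ with $a=b\cup y$, $b\subset v$. Order $v\cup y$ linearly, with $v$ first. Adjoin these entries in the order in which $b'$ precedes $b$ if $\max(b\triangle b')\in b$.

Enumerate $a$ increasingly. The rank which $f_a$ contributes is $\mu(a,Z)$, where
\[
Z_j=\{i\in v\setminus b:i<a_j\}\quad\text{if }a_j\in b,\qquad Z_j=(v\setminus b)\cup z\quad\text{if }a_j\in y.
\]
The set $v\setminus b$ has at least $N_0$ elements of each colour. So the total rank does not depend on $z$. Comparing with $z=\emptyset$ shows that $(F(vy))_y$ is an independent system. Now use Fact \ref{system} and finite character.
\end{proof}

\begin{proof}[Proof of Theorem \ref{euler}]
For a finite anchor $v$ and a finite $y$ disjoint from it, independence gives
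\begin{equation}\label{poly}
U(F(vy))=\sum_{y'\subset y}\varepsilon(y'),\qquad\varepsilon(y')=U\Big(F(vy')\Big/\bigcup_{y''\subsetneq y'}F(vy'')\Big).
\end{equation}
Here $\varepsilon(y')$ depends only on the number of elements of each colour in $y'$, and vanishes if $y'$ has more than $n$ elements. So $P_F$ exists. Since $P_{F^x}(m)=P_F(|x|+m)$, it suffices to prove the rest for $x=\emptyset$.

Let $V$ consist of $m\ge1$ disjoint anchors, each with exactly $N$ elements of each colour. For $s\in[V]^{k+1}$ put
\[
g_k=U(H(s)/\partial s),\qquad e_k=U(A(s)/H(s)).
\]
These numbers are finite and do not depend on $s$ or $m$. Enlarge the vertices of $s$ to dense sets, one at a time. By Lemma \ref{enlarge} and \eqref{rank}, $g_k=U(G_k)$ for $k\ge1$.

By Lemma \ref{core}, $U(B_1)=U(A(\emptyset))+e_0m$. For $k\ge1$ we pass from $B_k$ to $B_{k+1}$ in two steps. First adjoin the cores $H(s)$, $s\in[V]^{k+1}$. The $\binom{m-1}{k}$ cores which contain a fixed vertex are independent over $B_k$ and have rank $g_k$ over it, by Lemma \ref{skeleton}. The other cores are algebraic over them, by Lemma \ref{core}(2). Then adjoin the sets $A(s)$. Each contributes $e_k$, by Lemma \ref{core}(1). Therefore
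\[
P_F(mN,\dots,mN)=U(A(\emptyset))+\sum_{k=1}^{n-1}g_k\binom{m-1}{k}+\sum_{k=0}^{n-1}e_k\binom{m}{k+1}.
\]
This holds for all $m\ge1$, so it is an identity of polynomials. Put $m=0$ and use $\binom{-1}{k}=(-1)^k$ to get the formula. All the terms are non-negative for $m\ge1$, so $g_k=0$ when $k>\deg P_F$.
\end{proof}

\begin{cor}\label{groups}
Let $T$ be stable.
\begin{enumerate}
\item $T$ has an infinite type-definable group if and only if it has an indiscernible array which is not free.
\item If $F$ is rectangular of finite rank and some coefficient of $P_F$ is negative, then $T$ has an infinite type-definable group of finite rank.
\end{enumerate}
\end{cor}

\begin{proof}
(1) If $F$ is not free, some $G_k(x)$ is non-trivial. By Fact \ref{germs}(2) it has a non-trivial connected type-definable quotient, and such a group is infinite.

Conversely, let $G$ be an infinite type-definable group. We may assume that it is connected, and we put its parameters into $f_\emptyset$. Let $f_{ij}=a_ib_j$, where the $a_i,b_j$ are independent generic elements. Over $f_\emptyset$, the set $A(\{i\})$ is algebraic over $a_i$. Replacing all $a_i,b_j$ by $a_ig,g^{-1}b_j$ for a generic $g$ shows that $a_i$ is independent from the array. So $A(\{i\})=\acl f_\emptyset$, and likewise for $j$. The entry $f_{ij}$ is not in this set, but it is definable from three other entries. So the array is not free.

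(2) Suppose that $F$ is free. Then $U(A(x))$ is a non-negative combination of the products $\prod_c\binom{m_c}{l_c}$, where $m=|x|$. For large $x$ it equals $P_F(m)$, which is $O(\prod_cm_c)$. So only $l_c\le1$ occurs, and $P_F$ has no negative coefficient. Hence $F$ is not free, and we argue as in (1). The rank is finite by Theorem \ref{euler}.
\end{proof}

\section{Application}

When $P_F$ is linear, only $G_1$ survives, and the blocks can be removed from the conclusion.

\begin{thm}\label{linear}
Let $F$ be symmetric of finite rank, with $P_F(m)=\sum_c\lambda_cm_c+U(A(\emptyset))-d$. Let $u,v$ be distinct blocks of a partition as in Theorem \ref{main}, and let $M=A(v)$. There exist, over $M$:
\begin{enumerate}
\item stationary types $p_c$ of finite tuples, with $U(p_c)=\lambda_c$;
\item a connected type-definable group $G$ of rank $d$, which acts by germs on each $p_c$ and faithfully on their product;
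\item independent realizations $y_i\models p_c$, for $i\in u\cap I_c$, with $y_i\in\dcl(M\,F(v\cup\{i\}))$;
\end{enumerate}
such that for every finite $x\subset u$, the set $A(x)$ is interalgebraic over $M$ with the orbit of $y_x=(y_i)_{i\in x}$. By the orbit we mean the canonical base of $\stp(gy_x/My_x)$, where $g\in G$ is generic over $My_x$.
\end{thm}

The restriction of $F$ to $u$ is a copy of $F$, independent from $M$ over $A(\emptyset)$. So the theorem describes $F$ itself. The arrays classified in \cite{Levi} have $\lambda_1=\lambda_2=\lambda_3=1$ and $P_F(0)=-2$.

\begin{proof}
As $P_F$ is linear, in \eqref{poly} we have $\varepsilon(y')=0$ when $y'$ has at least two elements, and $\varepsilon(\{i\})=\lambda_c$ for $i\in I_c$. Hence for any dense $w$ and any $x$,
\begin{equation}\label{lin}
A(w\cup x)=\acl\big(A(w),\ A(w\cup\{i\}):i\in x\big).
\end{equation}
Taking $w$ outside a simplex $s$ with two vertices, we see that $H(s)=A(s)$. In particular, by \eqref{rank} and Theorem \ref{euler},
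\begin{equation}\label{d}
U(A(uv)/A(u)A(v))=U(G_1)=d.
\end{equation}

For a block $w$ and $i\notin w$, let $\xi_i^w$ enumerate $h(\{w,\{i\}\})$, compatibly with the permutations which fix $w$ pointwise. Then $\acl\xi_i^w=A(w\cup\{i\})$. These tuples are independent over $A(w)$. Those of colour $c$ are indiscernible over $F(w)$, so they realize one type $p_c^w$ over $A(w)$, of rank $\lambda_c$.

By Lemma \ref{dclcore}, $\xi_i^w$ and $\xi_i^{w'}$ are interdefinable over $F(ww')$, uniformly for $i\notin w\cup w'$ of a given colour. This gives coordinatewise germs $g_{ww'}:\bigotimes_cp_c^w\to\bigotimes_cp_c^{w'}$, defined over $A(ww')$. They satisfy the hypotheses of Lemma \ref{groupoid} over $B=B_1$, by Lemma \ref{skeleton}(2). Let $\widehat G$ be the vertex group at $v$. It is defined over $B_1(vw)$ for each $w\neq v$, and hence over $M$.

We compute its orbits. Take a third block $w$ and put $\xi=(\xi_i^v)_{i\in u}$, $\zeta=(\xi_i^w)_{i\in u}$ and $\alpha=g_{vw}$. Then $\alpha\xi=\zeta$, and these three tuples are pairwise independent over $B$. Let $(\beta,\xi')$ realize $\stp(\alpha,\xi/B\zeta)$, independently from the array over $B\zeta$. Each of $\beta$ and $\xi'$ is then independent from the array over $B$. So $g=\beta^{-1}\alpha$ is generic in $\widehat G$ over $B\xi$.

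The tuple $\xi$ is independent from $B_1(vw)\alpha\beta$ over $M$, so $g\xi=\beta^{-1}\zeta=\xi'$. By Lemma \ref{skeleton}(1), we conclude:
\begin{equation}\label{orbit}
g\xi\ \text{ realizes the non-forking extension of }\stp(\xi/MA(u))\text{ to }\acl(M\xi).
\end{equation}

Next we pass to finite tuples. For $\theta\models p_c^v$, choose a finite subtuple $\pi(\theta)$ with $\theta\in\acl(M\pi(\theta))$. Let $e(\theta)\in\dcl(M\theta)$ be the germ of $g\mapsto\pi(g\theta)$ at the generic type of $\widehat G$. It is a single imaginary. For $g$ generic over $\theta$ we have $\theta\in\acl(M,e(\theta),g)$, so $\theta\in\acl(M,e(\theta))$.

If $e(\theta)=e(\theta')$, and each of $\theta,\theta'$ is independent from $g'\in\widehat G$, then $e(g'\theta)=e(g'\theta')$, since the generic type is right invariant. So $\widehat G$ acts by germs on $p_c=\tp(e(\theta)/M)$. Let $G$ be its image in the germs of $\bigotimes_cp_c$, and let $y_i=e(\xi_i^v)$. The generic elements of $G$ belong to one definable family of functions, and every element is a product of two of them. So $G$ is type-definable. It is connected, and it has finite rank by \eqref{d}.

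Statement \eqref{orbit} holds for $y=(y_i)_{i\in u}$ in place of $\xi$. Any two elements of $G$ are jointly independent from some $y_i$ of each colour. Hence a generic $g$ lies in $\dcl(M,y,gy)$, and
\[
U(G)=U(gy/My)=U(y/MA(u))=d.
\]

Finally, let $x\subset u$ be finite. Lemma \ref{core}(1) and (3), applied to $F^x$, give $A(v\cup x)\ind_{A(x)}A(u)$. So $gy_x$ realizes the non-forking extension of $\stp(y_x/MA(x))$ to $\acl(My_x)$, and the orbit lies in $\acl(MA(x))$. Conversely, $A(x)\subset\acl(My_x)$ by \eqref{lin}, and hence also $A(x)\subset\acl(M,gy_x)$. These two tuples are independent over $M$ and the orbit. So $A(x)$ is algebraic over $M$ and the orbit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rational}]
We work in an algebraically closed field, with the elements of $K$ named. Take $n$ colours and independent transcendentals $a_i$, $i\in I$. Let $F$ be the rectangular array of the values $r(a_{i_1},\dots,a_{i_n})$. Call a set with one index of each colour a \emph{transversal}. Each argument of an entry is algebraic over that entry and its other arguments.

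\smallskip\noindent$(1)\Rightarrow(2)$. For $x$ with $m$ indices of each colour, put
\[
\Delta(m)=nm-U(F(x))=U(a_x/F(x)).
\]
If $z$ is a transversal outside $x$, then $a_z\in\acl(a_xF(xz))$, so $\Delta(m+1)=U(a_x/F(xz))\le\Delta(m)$. We have $\Delta(1)=n-1$ and $\Delta(n)>0$. Hence $\Delta(m)=\Delta(m+1)>0$ for some $m<n$, and for this $m$ we get $a_x\ind_{F(x)}F(xz)$.

Let $a'_{xz}$ realize $\stp(a_{xz}/F(xz))$, independently from $a_I$ over $F(xz)$. Then $a'_x\ind_{F(x)}a_I$. So the $a_i$, $i\notin x$, are independent transcendentals over $C=\acl(a_xa'_x)$. Also $a_i'\in\acl(Ca_i)$ for $i\in z$.

For each remaining index $j$, choose $a_j'$ with $(a_j,a_j')\equiv_C(a_i,a_i')$, where $i\in z$ has the colour of $j$. By stationarity, the pairs on any transversal outside $x$ have the same joint type over $C$ as those on $z$. Thus $a$ and $a'$ have the same table. For $x'\supset x$ of side $m'$ it follows that
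\[
U(F(x'))\le nm'-U(a'_{x'}/F(x'))\le nm'-U(a'_x/a_I)=nm'-\Delta(m).
\]

\smallskip\noindent$(2)\Rightarrow(3)$. The polynomial $P_F-\sum_cm_c$ is bounded on large boxes, so $P_F=\sum_cm_c-d$, with $d>0$. Also $A(\emptyset)=K$. Apply Theorem \ref{linear}, fix a transversal $z\subset u$, and let $K'=\acl(a_v)$. The argument of Lemma \ref{dense} shows that $F(I)\ind_MK'$.

For $i\in z$ of colour $c$, the element $y_i$ lies in $\dcl(K'a_i)$ and has rank one over $K'$. By L\"uroth's theorem we may replace it by an interdefinable element $\psi_c(a_i)$, where $\psi_c\in K'(t)$ is non-constant. A definable invertible germ of the line is a M\"obius map composed with a power of Frobenius. On $G$ the exponent of Frobenius is a bounded homomorphism to $\mathbb Z$, so it vanishes. Thus $G$ becomes an algebraic subgroup of $PGL_2^n$ of positive dimension. It contains a subgroup $E$, defined over $K'$, which is isomorphic to $\mathbb G_m$ or $\mathbb G_a$.

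Let $S\ne\emptyset$ be the set of colours on which $E$ acts non-trivially. After changing coordinates on the lines, $\tau\in E$ acts on the line $c\in S$ by $y\mapsto\tau^{l_c}y$ with $l_c\ne0$, or by $y\mapsto y+L_c(\tau)$ with $L_c$ a non-zero additive polynomial. In the first case let $l$ be a non-zero common multiple of the $l_c$, and put $\phi_c=\psi_c^{l/l_c}$. In the second case the Euclidean algorithm for additive polynomials gives non-zero additive $Q_c$ such that all the $Q_c\circ L_c$ are equal; put $\phi_c=Q_c\circ\psi_c$.

Fixing the ratios, respectively the differences, of the $\phi_c(a_i)$, and the coordinates outside $S$, defines a curve in the coordinates $y$. The closure of $Ey_z$ is one of its components. So the closure of $Gy_z$ is defined over the algebraic closure of these data and $K'$. By Theorem \ref{linear}, $r(a_z)$ is algebraic over them.

This is (3) over $K'$, and $|S|\ge2$ because $r$ depends on every variable. The existence of such $\phi_c$ and such an algebraic relation, of given degrees, is a first order statement. As $K\prec K'$, it holds over $K$.

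\smallskip\noindent$(3)\Rightarrow(1)$. A table of side $m$ is algebraic over $nm-1$ quantities.

\smallskip
For the last assertion let $n\ge3$ and
\[
r=t_1+t_nt_2+t_n^2t_3+\dots+t_n^{n-2}t_{n-1}+t_n^{n-1}.
\]
Take differences in $t_2$, and then in each $t_j$, $j<n$. This shows that a grid with the same table as a generic grid is obtained from it by a substitution $t_n\mapsto\tau t_n$, $t_j\mapsto\tau^{1-j}t_j+b_j$, with $\tau\ne0$. Such a substitution preserves the table exactly when the polynomial
\[
\sum_{j=1}^{n-1}b_j(\tau t_n)^{j-1}+(\tau^{n-1}-1)\,t_n^{n-1}
\]
vanishes at the chosen values of $t_n$. With $n-1$ values, the $b_j$ can be found for every $\tau$, so there is a constraint. With $n$ values the polynomial must be zero. This leaves finitely many substitutions, so there is no constraint.
\end{proof}

\begin{rem}
The function $t_1+t_2t_3+t_3^2$ has a constraint of side 2 and none of side 3, whereas the three forms in \cite{Levi} have constraints of every side. So \cite[Theorem 1.1]{Levi} should be read with the hypothesis under which it is proved in \cite[Theorem 6.2]{Levi}, that the tables of side 2 have dimension 4.
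\end{rem}

Corollary \ref{groups} gives a numerical test for the presence of a group. For fields, \cite{HZ} gives such a test when $P_F=2m_1+m_2-2$.

\begin{problem}
Which rank polynomials of rectangular arrays with entries of rank one force the existence of an infinite definable field?
\end{problem}

\end{document}
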